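\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\GO}{\mathrm{G/O}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\SK}{\Sigma_{\mathrm{K}}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\SVect}{\operatorname{SVect}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\Map}{\operatorname{Map}}
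\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lra}{\longrightarrow}

\title{TQFT invariants of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which homotopy spheres of dimension $d\geqslant 5$ can be distinguished by oriented topological quantum field theories. For $d\not\equiv 3 \bmod 4$ we construct a unitary TQFT that distinguishes all of them, including the Kervaire sphere. For $d\equiv 3\bmod 4$ we construct one that distinguishes any two whose difference does not bound a parallelisable manifold, which is optimal by a theorem of Gripaios and Randal-Williams. This completes the answer to a question of Reutter and Schommer-Pries. Over an arbitrary field, we also determine which functions on homotopy spheres arise from TQFTs with values in super vector spaces, and we show that non-semisimple theories are needed to realise them all.
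\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A $d$-dimensional topological quantum field theory (TQFT) assigns to every closed smooth $d$-manifold a number that can be computed by cutting the manifold into pieces. A basic question of the subject is how much of the smooth structure such numbers retain. Its cleanest instance concerns \textsl{exotic spheres}, where the smooth structure is the only thing to be seen. In this paper we settle that instance in all dimensions $d\geqslant5$.

Recall that the oriented homotopy $d$-spheres form a finite abelian group $\Theta_d$ under connected sum. Those that bound parallelisable manifolds form a subgroup $bP_{d+1}$, and the quotient $\Theta_d/bP_{d+1}$ embeds into the cokernel of the $J$-homomorphism. The group $bP_{d+1}$ is trivial for even~$d$. It is generated by the Milnor sphere for $d\equiv3\bmod 4$, and by the Kervaire sphere~$\SK$ for $d\equiv 1\bmod4$. By a TQFT we mean a symmetric monoidal functor on the oriented bordism category $\Bord_d$.

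Reutter and Schommer-Pries found TQFTs that detect the homotopy spheres which do not bound spin manifolds. These exist only for $d\equiv1,2\bmod 8$. They asked whether semisimple TQFTs distinguish all exotic spheres of dimension greater than four \cite[Question\,1.3]{RSP}. Gripaios and Randal-Williams \cite{GR} then proved that no TQFT with values in (super) vector spaces detects the subgroup
\begin{equation}
\Theta_d^0:=\begin{cases} bP_{d+1}&\text{if } d\equiv3\bmod4,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
This left open the Kervaire spheres and the rest of the cokernel of~$J$, beginning with the exotic 8-sphere; see \cite[Sect.\,1.1]{No} for a recent account of the question. Our first main result says that $\Theta_d^0$ is the only obstruction.

\begin{theorem}\label{thm:unitary}
Let $d\geqslant5$.
\begin{enumerate}
\item For every character $\lambda\colon\Theta_d\lra \mathrm U(1)$ that is trivial on $\Theta_d^0$ there is a unitary TQFT $\Zc_\lambda\colon\Bord_d\lra\Vect_\Cb$ with $\Zc_\lambda(S^d)>0$ and
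\begin{equation}
\Zc_\lambda(M\#\Sigma)=\lambda(\Sigma)\,\Zc_\lambda(M)
\end{equation}
for all non-empty bordisms~$M$ and all $\Sigma\in\Theta_d$.
\item There is a unitary TQFT $\Zc\colon\Bord_d\lra\Vect_\Cb$ such that for $\Sigma,\Sigma'\in\Theta_d$ we have $\Zc(\Sigma)=\Zc(\Sigma')$ if and only if $\Sigma-\Sigma'\in\Theta_d^0$.
\end{enumerate}
\end{theorem}

Unitary TQFTs are semisimple. Hence the question of \cite{RSP} has a positive answer in every dimension $d\not\equiv3\bmod4$, and in the remaining dimensions the spheres of \cite{GR} account for all counterexamples. In particular, an exotic Kervaire sphere is detected although it bounds a parallelisable manifold. In low dimensions the count is as follows:
\[
\begin{array}{l|ccccccccccc}
d&7&8&9&10&11&13&14&15&16&17&18\\ \hline
|\Theta_d|&28&2&8&6&992&3&2&16256&2&16&16\\
\text{classes up to spin bordism}&1&1&2&2&1&1&1&1&1&2&2\\
\text{classes seen by TQFTs}&1&2&8&6&1&3&2&2&2&16&16
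\end{array}
\]

\medskip

A finer question is which families of scalars $(\Zc(\Sigma))_{\Sigma\in\Theta_d}$ can occur. Our second main result answers it over every field.

\begin{theorem}\label{thm:realise}
Let $d\geqslant5$, let $\K$ be a field, and let $\varphi\colon\Theta_d\lra\K$ be any function. There is a TQFT $\Zc\colon\Bord_d\lra\SVect_\K$ with $\Zc(\Sigma)=\varphi(\Sigma)$ for all $\Sigma\in\Theta_d$ if and only if $\varphi$ is constant on the cosets of~$\Theta_d^0$. If $\K$ has positive characteristic, then $\Zc$ can be chosen with values in $\Vect_\K$.
\end{theorem}

Here semisimple theories do not suffice. In characteristic~$p$ they cannot detect homotopy spheres of $p$-power order (Proposition~\ref{prop:semisimple}).

\medskip

Our strategy is taken from the work of Carqueville, Meir and Szegedy \cite{CMS} on $r$-spin surfaces, and it has two ingredients. The first is to prescribe the invariants of closed manifolds, and only afterwards to build a theory, by dividing the linearised bordism category by its negligible morphisms (see also \cite{BHMV,KOK,Me}). The second is to multiply with small non-semisimple Frobenius algebras whose handle operator is nilpotent, in order to suppress unwanted invariants.

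The closed invariants are sums over $r$-th roots of the stable normal bundle, where the root is equipped with a fibre homotopy trivialisation (Section~\ref{sec:structures}). A manifold has only finitely many such structures, but on homotopy spheres they are as sensitive as framings. Their bordism classes detect $\Theta_d/bP_{d+1}$ (Section~\ref{sec:coker}). The Kervaire sphere is null-bordant, so it needs a secondary invariant. For suitable~$r$, the Arf invariant of a null-bordism depends only on its boundary (Section~\ref{sec:arf}). Because the Arf invariant is the sign of a finite Gauss sum, the resulting invariant factors through a finite-dimensional Hilbert space along every separating hypersurface (Section~\ref{sec:kervaire}). In Section~\ref{sec:categories} the first ingredient then gives Theorem~\ref{thm:unitary}, and the second gives Theorem~\ref{thm:realise}. Further relations to earlier work are discussed in Section~\ref{sec:connection}.

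\section{Homotopy spheres, $r$-structures and invariants}\label{sec:structures}

We collect the results on homotopy spheres that we use, introduce $r$-structures, and explain how to sum over them. Throughout, $d\geqslant5$, and manifolds are smooth, compact and oriented. We write $\overline M$ for $M$ with the opposite orientation. A \textsl{filling} of a closed manifold~$Y$ is a manifold whose boundary is identified with~$Y$. Framings are always stable.

\subsection{Homotopy spheres and TQFTs}

The following is due to Kervaire and Milnor \cite{KM}. The definition of the Arf invariant is recalled in Section~\ref{sec:arf}.

\begin{theorem}\label{thm:KM}
\begin{enumerate}
\item The group $\Theta_d$ is finite, and the inverse of $\Sigma$ is $\overline\Sigma$. Every homotopy sphere admits a framing. It lies in $bP_{d+1}$ if and only if it bounds a framed manifold.
\item If $d$ is even, then $bP_{d+1}=0$.
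\item If $d\equiv1\bmod4$, then $bP_{d+1}$ has order at most two. It is generated by $\SK=\partial P$, where $P$ is a framed manifold of Arf invariant one. A homotopy sphere that bounds a framed manifold of Arf invariant zero is diffeomorphic to~$S^d$.
\end{enumerate}
\end{theorem}

A TQFT $\Zc\colon\Bord_d\lra\Vect_\Cb$ is \textsl{unitary} if it lifts to finite-dimensional Hilbert spaces in such a way that $\Zc(\overline M)$ is the adjoint of $\Zc(M)$ for every bordism~$M$. Direct sums of unitary TQFTs are unitary, and their values on connected closed manifolds add. The obstruction mentioned in the introduction is \cite[Thm.\,1]{GR}, together with its extension to super vector spaces in the same paper:

\begin{theorem}\label{thm:GR}
Let $\K$ be a field, and let $\Zc$ be a $d$-dimensional TQFT with values in $\Vect_\K$ or $\SVect_\K$. Then $\Zc(M\#\Sigma)=\Zc(M)$ for all non-empty bordisms~$M$ and all $\Sigma\in\Theta_d^0$.
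\end{theorem}

\subsection{$r$-structures}

Let $\theta_1\colon\GO\lra\BSO$ be the homotopy fibre of $\BSO\lra\mathrm{BSG}$. The space $\GO$ classifies stable vector bundles with a fibre homotopy trivialisation. It is simply connected, its homotopy groups are finitely generated, and it is an infinite loop space under Whitney sum \cite{BV}. The homotopy fibre of~$\theta_1$ is $\mathrm{SG}$, whose homotopy groups are the finite groups $\pi_i^s$ for $i\geqslant1$.

For an integer $r\geqslant1$ let $[r]\colon\GO\lra\GO$ be multiplication by~$r$. Set $\theta_r:=\theta_1\circ[r]$, and let $\xi_r$ be the stable bundle classified by~$\theta_r$. It inherits a fibre homotopy trivialisation from~$\xi_1$. The homotopy fibre $\Phi_r$ of~$\theta_r$ is connected. Its homotopy groups are finite, because this holds for the fibres of $\theta_1$ and of~$[r]$.

\begin{definition}
An \textsl{$r$-structure} on a manifold~$M$ is a map of stable oriented vector bundles from the normal bundle $\nu_M$ to~$\xi_r$. A manifold with an $r$-structure is called an \textsl{$r$-manifold}. We write $\Omega_k^r$ for the bordism group of closed $r$-manifolds of dimension~$k$.
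\end{definition}

A framing is the same as an $r$-structure whose underlying map $M\lra\GO$ is constant at the base point.

Let $W$ be an $r$-manifold of dimension~$k$, embedded with large codimension~$l$. The trivialisation of~$\xi_r$ gives a map~$t$ from the Thom space of $\nu_W$ to~$S^l$ which has degree one on each fibre. Compose the Pontryagin--Thom collapse with the map that sends a normal vector~$v$ at $w\in W$ to $(w,t(v))$. The result is a stable map
\begin{equation}
\rho_W\colon S^k\lra W/\partial W ,
\end{equation}
where $W/\varnothing=W_+$. It represents the fundamental class, and it is compatible with collapsing onto submanifolds of codimension zero. The Thom spectrum of $\xi_r$ is the suspension spectrum of $\GO_+$. Hence pushing $\rho_W$ forward to $\GO$ gives the Pontryagin--Thom isomorphism
\begin{equation}\label{eq:PT}
\Omega_k^r\;\cong\;\pi_k^s(\GO_+)\;=\;\pi_k^s\oplus\widetilde\pi_k^s(\GO),
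\end{equation}
whose first summand is the framed bordism group.

We use the following convention for gluing. A closed $r$-manifold~$Y$ is embedded in $\{0\}\times\R^\infty$, and its fillings are embedded in $(-\infty,0]\times\R^\infty$, cylindrically near~$Y$. Reflection in the first coordinate carries a filling~$N$, its normal bundle and its $r$-structure to a \textsl{mirror image}~$N^*$. If $M$ and~$N$ are fillings whose $r$-structures extend that of~$Y$, then $M\cup N^*$ is a closed $r$-manifold with underlying oriented manifold $M\cup_Y\overline N$. Each filling gives a null-homotopy of the Pontryagin--Thom map of~$Y$, and the class of $M\cup N^*$ is the difference of the two null-homotopies. Hence
\begin{equation}\label{eq:cocycle}
[M\cup M'^*]=[M\cup N^*]-[M'\cup N^*]
\end{equation}
for any three such fillings $M,M',N$. For closed~$M$ we have $[M^*]=-[M]$.

\begin{lemma}\label{lem:spheres}
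Let $\Sigma$ and $\Sigma'$ be homotopy $d$-spheres with $r$-structures.
\begin{enumerate}
\item For some $r$-structure on $\Sigma\#\overline{\Sigma'}$ there is an $r$-bordism from $\Sigma\sqcup\Sigma'^*$ to $\Sigma\#\overline{\Sigma'}$ which is homotopy equivalent to $S^d\vee S^d$.
\item If $[\Sigma]=0$ in $\Omega_d^r$, then the $r$-structure of $\Sigma$ is homotopic to a framing that extends over a filling. In particular $\Sigma\in bP_{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), attach a 1-handle to the cylinder over $\Sigma\sqcup\Sigma'^*$. The structure extends over the handle because $\Phi_r$ is connected.

For (2), let $a\in\pi_d(\GO)$ be the class of the underlying map $S^d\simeq\Sigma\lra\GO$. The composite of $\rho_\Sigma$ with $\Sigma_+\lra\Sigma$ has degree one. So the second component of $[\Sigma]$ in~\eqref{eq:PT} is the stabilisation of~$a$. Since $\GO$ is an infinite loop space, it is a retract of $\Omega^\infty\Sigma^\infty\GO$, and stabilisation is injective on its homotopy groups. Thus $a=0$. Lifting a null-homotopy to a homotopy of bundle maps deforms the structure to a framing. The framed bordism class of this framing is the first component of $[\Sigma]$, which also vanishes.
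\end{proof}

\subsection{Positive invariants and sums over structures}\label{sec:sums}

An \textsl{invariant} of $r$-manifolds is a complex-valued function on closed $r$-manifolds of dimension~$d$ that is unchanged under diffeomorphisms and under homotopies of the structure.

\begin{definition}\label{def:positive}
An invariant~$f$ of $r$-manifolds is \textsl{positive} if the following conditions hold.
\begin{enumerate}
\item $f(\varnothing)=1$ and $f(M\sqcup M')=f(M)f(M')$.
\item For every closed $r$-manifold~$Y$ of dimension $d-1$ there is a \textsl{finite-dimensional} Hilbert space~$H_Y$, and a vector $\psi_M\in H_Y$ for each $r$-manifold~$M$ filling~$Y$, such that $f(M\cup M'^*)=\langle\psi_M,\psi_{M'}\rangle$ for all $M,M'$.
\end{enumerate}
Inner products are linear in the first variable. Positive invariants of oriented manifolds are defined in the same way.
\end{definition}

Recall that a space~$X$ is \textsl{$\pi$-finite} if it has finitely many components, and each of them has finite homotopy groups, almost all trivial. For a function $g\colon\pi_0X\lra\Cb$ one sets
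\begin{equation}
\int_X g:=\sum_{[x]\in\pi_0X}g(x)\prod_{j\geqslant1}|\pi_j(X,x)|^{(-1)^j}.
\end{equation}
For a fibration $X\lra B$ of $\pi$-finite spaces with fibres~$X_b$, the long exact homotopy sequence gives the Fubini formula $\int_Xg=\int_{b\in B}\int_{X_b}g$, see \cite{Qu} or \cite[Sect.\,2.1]{RSP}.

To apply this we truncate. Let $\GO\lra B_r\lra\BSO$ be the Moore--Postnikov factorisation of~$\theta_r$ in which the fibre of the second map is the $(d+1)$-type $\Phi_r'$ of~$\Phi_r$. For a manifold~$M$, let $\Sc(M)$ be the space of bundle maps from $\nu_M$ to the universal bundle over~$B_r$. This is the space of homotopy lifts of $\nu_M\colon M\lra\BSO$ to~$B_r$. Since $B_r$ and $\BSO$ are simply connected, $B_r\lra\BSO$ is a finite tower of principal fibrations with fibres $K(\pi_i\Phi_r',i)$. Induction along the tower gives
\begin{equation}\label{eq:bound}
|\pi_j\Sc(M)|\leqslant\prod_{i=1}^{d+1}\big|H^{i-j}(M;\pi_i\Phi_r')\big|
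\end{equation}
for all $j\geqslant0$ and all base points. So $\Sc(M)$ is $\pi$-finite.

The fibre of $\GO\lra B_r$ is $(d+1)$-connected. Hence for $\dim M\leqslant d$ the components of $\Sc(M)$ are exactly the homotopy classes of $r$-structures on~$M$. The same holds relative to a fixed $r$-structure~$y$ on $\partial M$, in which case we write $\Sc(M,y)$ for the space of extensions.

\begin{lemma}\label{lem:sum}
If $f$ is a positive invariant of $r$-manifolds, then
\begin{equation}\label{eq:sum}
F(M):=\int_{b\in\Sc(M)}f(M,b)
\end{equation}
is a positive invariant of oriented manifolds.
\end{lemma}

\begin{proof}
Condition (1) holds because $\Sc$ turns disjoint unions into products. Let $M$ and~$M'$ be oriented fillings of~$Y$. Choose an $r$-structure~$y$ in each component of $\Sc(Y)$. Restriction $\Sc(M\cup_Y\overline{M'})\lra\Sc(Y)$ is a fibration, and reflection identifies its fibre over~$y$ with $\Sc(M,y)\times\Sc(M',y)$. Therefore
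\begin{equation}
F(M\cup_Y\overline{M'})=\int_{y\in\Sc(Y)}\Big\langle\int_{b\in\Sc(M,y)}\psi_{(M,b)}\,,\ \int_{b'\in\Sc(M',y)}\psi_{(M',b')}\Big\rangle .
\end{equation}
The weights in the outer integral are positive. So the right-hand side is an inner product in the finite-dimensional space $\bigoplus_yH_{(Y,y)}$, which proves condition (2).
\end{proof}

\section{Examples of positive invariants}\label{sec:examples}

In this section we construct the closed invariants from which our TQFTs are built.

\begin{proposition}\label{prop:invariants}
Let $\lambda$ be a character of $\Theta_d$ that is trivial on~$\Theta_d^0$. There are $r\geqslant1$, $c>0$ and a positive invariant~$f$ of $r$-manifolds such that
\begin{enumerate}
\item $f(\Sigma,b)=c\,\lambda(\Sigma)$ for every $\Sigma\in\Theta_d$ and \textsl{every} $r$-structure~$b$ on~$\Sigma$, and
\item $f$ takes only finitely many values on $\Z/2$-homology spheres.
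\end{enumerate}
\end{proposition}

We treat characters that are trivial on $bP_{d+1}$ in Section~\ref{sec:coker}, and the remaining ones in Sections~\ref{sec:arf} and~\ref{sec:kervaire}.

\subsection{The invariants related to the cokernel of $J$}\label{sec:coker}

\begin{proof}[Proof of Proposition~\ref{prop:invariants} if $\lambda$ is trivial on $bP_{d+1}$]
Take $r=1$. By Lemma~\ref{lem:spheres}(1), the classes of homotopy spheres with 1-structures form a subgroup of~$\Omega_d^1$. If $[\Sigma,b]=[\Sigma',b']$, then $\Sigma-\Sigma'\in bP_{d+1}$ by both parts of that lemma. So $\omega[\Sigma,b]:=\lambda(\Sigma)$ is a well-defined character of this subgroup. The group of roots of unity is divisible, so $\omega$ extends to a homomorphism from $\Omega_d^1$ to the roots of unity. Its image is finite, since $\Omega_d^1$ is finitely generated by~\eqref{eq:PT}.

Set $f(M):=\omega[M]$. This is multiplicative, and it satisfies (1) and (2) with $c=1$. If $Y$ has a filling~$N$, put $H_Y:=\Cb$ and $\psi_M:=\omega[M\cup N^*]$. Then $f(M\cup M'^*)=\psi_M\overline{\psi_{M'}}$ by~\eqref{eq:cocycle}.
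\end{proof}

\subsection{The Arf invariant of an $r$-manifold}\label{sec:arf}

For the rest of Section~\ref{sec:examples} we assume that $\lambda$ is non-trivial on $bP_{d+1}$. By Theorem~\ref{thm:KM} this means
\begin{equation}
d=2n-1\ \text{ with $n$ odd},\qquad\SK\neq0\ \text{ in }\Theta_d,\qquad\lambda(\SK)=-1 .
\end{equation}
Cohomology has coefficients in $\Z/2$ unless others are indicated, and $K_n:=K(\Z/2,n)$.

We use the description of the Kervaire form due to Browder and Brown \cite{Bd,Bn}. One has $\widetilde\pi_{2n}^s(K_n)\cong\Z/2$. For an $r$-manifold~$W$ of dimension~$2n$, the function
\begin{equation}
q_W\colon H^n(W,\partial W)=[W/\partial W,K_n]\lra\Z/2,\qquad x\longmapsto x\circ\rho_W
\end{equation}
satisfies $q_W(x+y)=q_W(x)+q_W(y)+x\cdot y$, where $x\cdot y:=\langle x\cup y,[W]\rangle$. If $W$ is framed and its boundary is empty or a homotopy sphere, then the Arf invariant of $q_W$ is the one in Theorem~\ref{thm:KM}. By construction, $q_W$ is unchanged under taking mirror images. It is also compatible with extension by zero from submanifolds of codimension zero.

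By Lefschetz duality, the radical~$R$ of the form $x\cdot y$ is the image of the coboundary map $\delta\colon H^{n-1}(\partial W)\lra H^n(W,\partial W)$. These classes are extended by zero from a collar. So $q_W\circ\delta$ is the function $q_{\partial W\times[0,1]}$, and it depends only on~$\partial W$.

\begin{definition}
A closed $r$-manifold~$M$ of dimension~$d$ is \textsl{admissible} if $q_{M\times[0,1]}=0$.
\end{definition}

Homotopy spheres are admissible, and a disjoint union is admissible if and only if each of its components is. Consider the Gauss sum
\begin{equation}
G(W):=\sum_{x\in H^n(W,\partial W)}(-1)^{q_W(x)}.
\end{equation}
If $\partial W$ is not admissible, then $q_W$ restricts to a non-zero linear form on~$R$, and $G(W)=0$. If $\partial W$ is admissible, then $q_W$ descends to a non-degenerate quadratic form on the quotient by~$R$. We write $\Arf(W)$ for the Arf invariant of that form, so that
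\begin{equation}\label{eq:gauss}
G(W)=(-1)^{\Arf(W)}\big(|H^n(W,\partial W)|\cdot|R|\big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:additive}
Let $W'$ and~$W''$ have admissible boundaries, and let $W$ be obtained by gluing them along a union~$M$ of boundary components. Then $\Arf(W)=\Arf(W')+\Arf(W'')$.
\end{lemma}

\begin{proof}
Let $j\colon H^n(W',\partial W')\oplus H^n(W'',\partial W'')\lra H^n(W,\partial W)$ be extension by zero. Then $q_W\circ j=q_{W'}\oplus q_{W''}$, and the image of~$j$ is the kernel of restriction to~$M$. Let $L$ consist of the classes $j(\delta a,0)$ with $a\in H^{n-1}(M)$. Since $M$ is admissible, $q_W$ vanishes on~$L$. We have $j(\delta a,0)\cdot x=\langle a\cup x|_M,[M]\rangle$, so $L^\perp$ is the image of~$j$. For $x\notin L^\perp$ we get
\[
\sum_{y\in L}(-1)^{q_W(x+y)}=(-1)^{q_W(x)}\sum_{y\in L}(-1)^{x\cdot y}=0 .
\]
Hence only $L^\perp$ contributes to $G(W)$, and $G(W)=G(W')G(W'')/|\ker j|$. Now compare signs.
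\end{proof}

If a closed $r$-manifold~$W$ bounds an $r$-manifold~$X$, then $q_W$ vanishes on the image of $H^n(X)$, which has half the dimension of $H^n(W)$. Thus the Arf invariant defines a homomorphism $\kappa_r\colon\Omega_{2n}^r\lra\Z/2$. The next lemma is the reason for taking roots.

\begin{lemma}\label{lem:chooser}
There is an $r\geqslant1$ with $\kappa_r=0$.
\end{lemma}

\begin{proof}
An $r$-structure induces a 1-structure with the same map~$\rho_W$. In terms of~\eqref{eq:PT} this says $\kappa_r=\kappa_1\circ[r]_*$, and $[r]_*$ preserves both summands.

The map $\kappa_1$ vanishes on~$\pi_{2n}^s$. Otherwise the connected sum of~$P$ with a closed framed manifold of Arf invariant one would be a framed filling of~$\SK$ of Arf invariant zero. By Theorem~\ref{thm:KM}(3) this contradicts $\SK\neq0$. It therefore suffices to find~$r$ such that $[r]_*$ is zero on $\widetilde\pi_{2n}^s(\GO)\otimes\Z/2$.

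Let $k>2n$ be a power of two. On the connected Hopf algebra $H_*(\GO;\Z/2)$, the map $[k]_*$ is the $k$-th convolution power of the identity. Write the identity as $u+v$, where $u$ is the convolution unit and $v$ is the projection onto positive degrees. In characteristic two we get $[k]_*=u+v^{*k}$, and $v^{*k}$ vanishes in degrees below~$k$. So $[k]_*$ is zero on $\widetilde H_i(\GO;\Z/2)$ for $i\leqslant2n$. By the long exact coefficient sequences, it is nilpotent on $\widetilde H_i(\GO;C)$ for $i\leqslant 2n$ and every finite abelian 2-group~$C$.

Let $E$ be the mod~2 Moore spectrum. It is connective, and its homotopy groups are finite 2-groups. By the Atiyah--Hirzebruch spectral sequence, $[k]_*$ is nilpotent on $\widetilde E_{2n}(\GO)$. This group naturally contains $\widetilde\pi_{2n}^s(\GO)\otimes\Z/2$. Hence we can take $r$ to be a sufficiently high power of~$k$.
\end{proof}

We fix such an~$r$ from now on. We also need a normalised form of the Gauss sum. Write $e$ for the Euler characteristic, and set
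\begin{equation}
I(W):=2^{e(W)/2}\int_{\Map_*(W/\partial W,K_n)}(-1)^{q_W},\qquad
s(M):=\sum_{i<n}(-1)^i\dim H^i(M).
\end{equation}

\begin{lemma}\label{lem:normalise}
If $\partial W$ is admissible, then $I(W)=(-1)^{\Arf(W)}\,2^{s(\partial W)/2}$. Otherwise $I(W)=0$.
\end{lemma}

\begin{proof}
Put $h_i:=\dim H^i(W,\partial W)$, and
\[
h:=\sum_{i<n}(-1)^ih_i,\qquad w:=\sum_{i<n}(-1)^i\dim H^i(W).
\]
The $j$-th homotopy group of the mapping space is $H^{n-j}(W,\partial W)$ at every base point. Since $n$ is odd, every component has weight $2^{-h}$, so $I(W)=2^{e(W)/2-h}G(W)$. This proves the second claim.

The exact sequence of the pair $(W,\partial W)$, cut off at~$R$, gives $\dim R=h-w+s(\partial W)$. Lefschetz duality gives $e(W)=w-h_n+h$. By~\eqref{eq:gauss}, in the admissible case the exponent of~2 in $I(W)$ is
\[
\tfrac12(w-h_n+h)-h+\tfrac12\big(h_n+h-w+s(\partial W)\big)=\tfrac12s(\partial W).\qedhere
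\]
\end{proof}

\subsection{The invariants related to the Kervaire sphere}\label{sec:kervaire}

Call two admissible manifolds equivalent if there is an $r$-bordism of Arf invariant zero between them. Cylinders over admissible manifolds have Arf invariant zero. By Lemma~\ref{lem:additive} we obtain an equivalence relation. The equivalence classes $\{M\}$ form an abelian group~$\tOm$ under disjoint union, with $\{M^*\}=-\{M\}$.

Let $\tau:=\{\partial P\}$ be the class of the Kervaire sphere with its bounding framing. Since $P\sqcup P$ has Arf invariant zero, $2\tau=0$. Adding a copy of~$P$ to a filling of Arf invariant one shows that
\begin{equation}\label{eq:boundary}
\{\partial W\}=\Arf(W)\cdot\tau\qquad\text{whenever $\partial W$ is admissible.}
\end{equation}
Thus $\tau$ generates the kernel of the forgetful map $\tOm\lra\Omega_d^r$. As $d$ is odd, we have $H_d(\GO;\Q)\cong H_d(\BSO;\Q)=0$. So $\Omega_d^r$ is finite by~\eqref{eq:PT}, and hence $\tOm$ is finite.

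\begin{lemma}\label{lem:character}
There is a character $\omega\colon\tOm\lra\mathrm U(1)$ such that $\omega\{\Sigma,b\}=\lambda(\Sigma)$ for every homotopy sphere~$\Sigma$ and every $r$-structure~$b$ on it.
\end{lemma}

\begin{proof}
The bordism in Lemma~\ref{lem:spheres}(1) has no homology in degree~$n$, so its Arf invariant is zero. Hence the classes $\{\Sigma,b\}$ form a subgroup of~$\tOm$. The formula defines a character of this subgroup provided that $\{\Sigma,b\}=0$ implies $\Sigma\cong S^d$, and we can then take any extension to~$\tOm$.

So suppose that $(\Sigma,b)=\partial W$ with $\Arf(W)=0$. By Lemma~\ref{lem:spheres}(2) we may assume that $b$ is a framing which extends over a filling~$V$. Then $W\cup V^*$ is a closed $r$-manifold. Lemmas~\ref{lem:chooser} and~\ref{lem:additive} give
\[
0=\Arf(W\cup V^*)=\Arf(W)+\Arf(V)=\Arf(V).
\]
By Theorem~\ref{thm:KM}(3), $\Sigma\cong S^d$.
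\end{proof}

We now define
\begin{equation}\label{eq:f}
f(M):=\begin{cases}2^{s(M)/2}\,\omega\{M\}&\text{if $M$ is admissible,}\\0&\text{otherwise.}\end{cases}
\end{equation}
This invariant is multiplicative, and $f(M^*)=\overline{f(M)}$. We have $\omega(\tau)=\lambda(\SK)=-1$. Hence \eqref{eq:boundary} and Lemma~\ref{lem:normalise} show that
\begin{equation}\label{eq:bulk}
f(\partial W)=I(W)\qquad\text{for every $r$-manifold $W$ of dimension $2n$.}
\end{equation}

\begin{lemma}\label{lem:positive}
The invariant \eqref{eq:f} is positive.
\end{lemma}

\begin{proof}
Let $Y$ be a closed $r$-manifold of dimension $d-1$. Call two fillings $M,M'$ of~$Y$ \textsl{related} if $[M\cup M'^*]$ lies in the image of $\tOm\lra\Omega_d^r$. By~\eqref{eq:cocycle} this is an equivalence relation, and it has at most $|\Omega_d^r|$ classes. If $M$ and~$M'$ are not related, then $M\cup M'^*$ is not admissible, so $f(M\cup M'^*)=0$. It is therefore enough to construct a Hilbert space for each class and to take the orthogonal direct sum.

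Fix a filling~$N$. For each filling~$M$ related to~$N$, choose a closed admissible manifold~$A_M$ and an $r$-manifold~$W_M$ with
\[
\partial W_M=(M\sqcup A_M)\cup N^*.
\]
We regard $W_M$ as a manifold with corner~$Y$ and two faces, $M\sqcup A_M$ and~$N^*$. Embed it in the quadrant $\{t_1\leqslant0,\ t_2\leqslant0\}\times\R^\infty$ with the first face in $\{t_2=0\}$ and the second face in $\{t_1=0\}$. We arrange that the second face, with its $r$-structure, is the same for all~$M$. Given $M$ and~$M'$, reflect $W_{M'}$ in the coordinate~$t_1$ and glue it to~$W_M$ along this common face. The result is an $r$-manifold~$W$ with
\[
\partial W=(M\cup M'^*)\sqcup A_M\sqcup A_{M'}^*,\qquad e(W)=e(W_M)+e(W_{M'})-e(N).
\]
By~\eqref{eq:bulk},
\begin{equation}\label{eq:factor}
f(M\cup M'^*)\,f(A_M)\,\overline{f(A_{M'})}=I(W).
\end{equation}

We now cut the integral in $I(W)$ along the common face. Put $\widehat N:=N/Y$ and $\widehat W_M:=W_M/(M\sqcup A_M)$, so that
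\[
W/\partial W=\widehat W_M\cup_{\widehat N}\widehat W_{M'} .
\]
Let $\rho\colon S^{2n-1}\lra\widehat N$ be the stable collapse map of the common face. The collapse map of~$W_M$ is a stable null-homotopy~$\eta_M$ of the composite of~$\rho$ with $\widehat N\lra\widehat W_M$. The map $\rho_W$ is the difference of the null-homotopies $\eta_M$ and~$\eta_{M'}$.

Choose one map $u\colon\widehat N\lra K_n$ in each of the finitely many based homotopy classes. Let $E_M(u)$ be the space of extensions of~$u$ over~$\widehat W_M$. If $u\circ\rho$ is not stably null-homotopic, then $E_M(u)$ is empty for all~$M$, and we set $\phi_M(u):=0$. Otherwise we fix a stable null-homotopy~$\eta_u$ of $u\circ\rho$, independently of~$M$. For $x\in E_M(u)$ let
\[
\epsilon(x)\in\widetilde\pi_{2n}^s(K_n)=\Z/2
\]
be the difference of the null-homotopies $x\circ\eta_M$ and~$\eta_u$. This depends only on the component of~$x$, and we set
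\[
\phi_M(u):=\int_{x\in E_M(u)}(-1)^{\epsilon(x)}\in\Q .
\]

Restriction $\Map_*(W/\partial W,K_n)\lra\Map_*(\widehat N,K_n)$ is a fibration, and its fibre over~$u$ is $E_M(u)\times E_{M'}(u)$. By the description of~$\rho_W$, the value of $q_W$ on a pair $(x,x')$ in this fibre is $\epsilon(x)-\epsilon(x')$. The Fubini formula gives
\begin{equation}\label{eq:cut}
I(W)=2^{e(W)/2}\int_{u\in\Map_*(\widehat N,K_n)}\phi_M(u)\,\phi_{M'}(u).
\end{equation}
Equip the finite-dimensional space of functions $H^n(N,Y)\lra\Cb$ with the inner product $\langle\phi,\phi'\rangle:=\int_u\phi(u)\overline{\phi'(u)}$. Since $A_M$ is admissible, $f(A_M)\neq0$, and we can define
\[
\psi_M:=2^{e(W_M)/2-e(N)/4}\,f(A_M)^{-1}\,\phi_M .
\]
Then \eqref{eq:factor} and~\eqref{eq:cut} say that $f(M\cup M'^*)=\langle\psi_M,\psi_{M'}\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariants} if $\lambda$ is non-trivial on $bP_{d+1}$]
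Take $r$ from Lemma~\ref{lem:chooser} and $f$ from~\eqref{eq:f}. It is positive by Lemma~\ref{lem:positive}. A $\Z/2$-homology sphere~$M$ is admissible and has $s(M)=1$, so $f(M)=\sqrt2\,\omega\{M\}$. Now (1) holds with $c=\sqrt2$ by Lemma~\ref{lem:character}, and (2) holds because $\tOm$ is finite.
\end{proof}

\section{From invariants to TQFTs}\label{sec:categories}

In this section we turn the invariants of Section~\ref{sec:examples} into symmetric monoidal functors, and prove the two theorems of the introduction.

\subsection{Unitary TQFTs}

Recall that a \textsl{symmetric tensor $*$-category} is a rigid $\Cb$-linear symmetric monoidal category with finite-dimensional Hom spaces and $\End(\mathbf 1)=\Cb$, equipped with a compatible antilinear involution $a\longmapsto a^\dagger$. One requires that $a^\dagger a=0$ only for $a=0$, that the structure isomorphisms are unitary, and that direct sums and images of projections exist. We use the Doplicher--Roberts theorem \cite{DR} in the following form, see also~\cite{Mu}.

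\begin{theorem}\label{thm:DR}
Every symmetric tensor $*$-category is equivalent, as a symmetric tensor $*$-category, to the category of finite-dimensional unitary representations of a compact group. Here the symmetry is that of super vector spaces, for the grading defined by a central element~$z$ with $z^2=1$.
\end{theorem}

The next statement is a finite-dimensional version of the reconstruction theorem of McNamara and Wang \cite{MW}. We include a proof, which uses the category attached to a character in \cite[Sect.\,4.2]{CMS} and~\cite{Me}.

\begin{proposition}\label{prop:reconstruct}
For every positive invariant~$F$ of oriented manifolds there is a unitary TQFT $\Zc\colon\Bord_d\lra\Vect_\Cb$ with $\Zc(M)=F(M)$ for all closed~$M$.
\end{proposition}

\begin{proof}
Linearise $\Bord_d$ over~$\Cb$, and extend $M\longmapsto\overline M$ to an antilinear involution~$\dagger$. For an endomorphism~$a$, let $\tr(a)$ be the value of~$F$ on its categorical trace, which is obtained by gluing the source to the target. Bordisms $M,M'\colon Y\lra Y'$ are fillings of $\overline Y\sqcup Y'$, and $\tr(M'^\dagger M)=F(M\cup\overline{M'})$. So $\tr(b^\dagger a)$ is a positive semi-definite form of finite rank on each Hom space.

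By the Cauchy--Schwarz inequality, its null vectors are exactly the negligible morphisms, that is, those~$a$ with $\tr(ba)=0$ for all~$b$. They form a tensor ideal. This ideal is preserved by~$\dagger$, because $\tr(a^\dagger a)=\tr(aa^\dagger)$. Let $\Cc_F$ be the quotient by this ideal, completed under direct sums and images of projections. In $\Cc_F$ every closed manifold~$M$ equals the scalar $F(M)$, since $F$ is multiplicative. The Hom spaces are finite-dimensional, and $\tr(a^\dagger a)>0$ for $a\neq0$. Duals and the unitary symmetry are inherited from $\Bord_d$. Hence $\Cc_F$ is a symmetric tensor $*$-category, and Theorem~\ref{thm:DR} applies.

The image of a non-zero projection~$p$ has categorical dimension $\tr(p)=\tr(p^\dagger p)>0$. A non-zero representation on which $z$ acts by $-1$ has negative categorical dimension. So there are no such representations, and the forgetful functor to Hilbert spaces is symmetric monoidal. Its composite with $\Bord_d\lra\Cc_F$ is the required TQFT.
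\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
For (1), take $r$, $c$ and~$f$ from Proposition~\ref{prop:invariants}. By Lemma~\ref{lem:sum} and Proposition~\ref{prop:reconstruct} there is a unitary TQFT~$\Zc_\lambda$ whose values on closed manifolds are given by~\eqref{eq:sum}. A homotopy sphere~$\Sigma$ admits a framing, so $\Sc(\Sigma)\simeq\Map(S^d,\Phi_r')$. Therefore
\begin{equation}
\Zc_\lambda(\Sigma)=c_\lambda\,\lambda(\Sigma),\qquad\text{where}\quad c_\lambda:=c\int_{\Map(S^d,\Phi_r')}1\;>\;0 .
\end{equation}
Let $v_\Sigma\in\Zc_\lambda(S^{d-1})$ be the vector defined by $\Sigma$ with an open disc removed. Then
\[
\langle v_\Sigma,v_{\Sigma'}\rangle=\Zc_\lambda(\Sigma\#\overline{\Sigma'})=c_\lambda\,\lambda(\Sigma)\overline{\lambda(\Sigma')} .
\]
It follows that $v_\Sigma-\lambda(\Sigma)v_{S^d}$ has norm zero, so $v_\Sigma=\lambda(\Sigma)v_{S^d}$. Inserting this into $M$ with an open disc removed gives $\Zc_\lambda(M\#\Sigma)=\lambda(\Sigma)\Zc_\lambda(M)$.

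For (2), consider $\Zc:=\bigoplus_\lambda\Zc_\lambda^{\oplus m_\lambda}$, where $\lambda$ runs over the characters of $\Theta_d/\Theta_d^0$ and the $m_\lambda$ are positive integers. Then $\Zc(\Sigma)=\sum_\lambda m_\lambda c_\lambda\lambda(\Sigma)$, which is constant on the cosets of~$\Theta_d^0$. Characters separate the elements of $\Theta_d/\Theta_d^0$. So for $\Sigma-\Sigma'\notin\Theta_d^0$, the equation $\Zc(\Sigma)=\Zc(\Sigma')$ confines $(m_\lambda)$ to a proper linear subspace. Finitely many proper subspaces do not contain all tuples of positive integers, and any tuple outside them gives the required TQFT.
\end{proof}

\subsection{Non-semisimple TQFTs}

Let $\K$ be a field. We need a commutative Frobenius algebra~$A$ with counit~$\varepsilon$ such that $\varepsilon(1)=1$ and the handle element vanishes. We use the following variants of the algebras with nilpotent handle operator in \cite[Sect.\,3]{CMS}; compare also~\cite{KOK}.
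\begin{itemize}
\item In characteristic $p>0$, let $A:=\K[x]/(x^p)\in\Vect_\K$. Set $\varepsilon(1)=\varepsilon(x^{p-1})=1$, and let $\varepsilon$ vanish on the other monomials.
\item In characteristic zero, let $A\in\SVect_\K$ be the exterior algebra on two odd generators $x,y$. Set $\varepsilon(1)=\varepsilon(xy)=1$ and $\varepsilon(x)=\varepsilon(y)=0$.
\end{itemize}
In both cases $A$ is local, and $\varepsilon$ is non-zero on its one-dimensional socle. So the pairing $\varepsilon(ab)$ is non-degenerate. If $h$ is the handle element, then $\varepsilon(ha)$ is the (super) trace of multiplication by~$a$. This vanishes for nilpotent~$a$. It also vanishes for $a=1$, since the (super) dimension of~$A$ is zero in~$\K$. Hence $h=0$, and the 2-dimensional TQFT of~$A$ vanishes on all connected bordisms of positive genus.

\begin{proposition}\label{prop:handle}
Let $g$ be a $\K$-valued diffeomorphism invariant of connected closed oriented $d$-manifolds with the following properties.
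\begin{enumerate}
\item If $M$ contains a connected closed oriented hypersurface with connected complement, then $g(M)=0$.
\item For every connected closed $(d-1)$-manifold~$Y$, the matrix $g(M\cup_YN)$ has finite rank. Here $M$ and~$N$ run over the connected fillings of $Y$ and~$\overline Y$, respectively.
\end{enumerate}
Then there is a TQFT $\Zc\colon\Bord_d\lra\SVect_\K$ which agrees with~$g$ on connected closed manifolds. In positive characteristic it takes values in $\Vect_\K$.
\end{proposition}

\begin{proof}
For connected~$Y$, let $V(Y)$ be the span of the connected fillings of~$Y$ modulo the radical of the pairing in~(2). We view it as a purely even space. It is finite-dimensional and dual to $V(\overline Y)$. Set $\Zc(Y):=V(Y)\otimes A$, and use the pairing of~$A$ to identify $\Zc(\overline Y)$ with its dual.

Let $W$ be a connected $d$-manifold with boundary components $Y_1,\dots,Y_k$. Consider the function
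\[
(N_1,\dots,N_k)\longmapsto g(W\cup N_1\cup\dots\cup N_k)
\]
of connected fillings $N_i$ of~$\overline{Y_i}$. If all variables except the $i$-th are fixed, it is given by pairing with a connected filling of~$Y_i$. So it descends to a multilinear form on the spaces $V(\overline{Y_i})$, that is, to a vector $v_W\in\bigotimes_iV(Y_i)$. Let $a_k\in A^{\otimes k}$ be the value of the 2-dimensional TQFT of~$A$ on the sphere with $k$ outgoing circles. We set
\[
\Zc(W):=v_W\otimes a_k\;\in\;\bigotimes_i\Zc(Y_i),
\]
and we extend $\Zc$ to disconnected manifolds by tensor products. For $k=0$ we get $\Zc(W)=g(W)$, since $a_0=\varepsilon(1)=1$.

These data are natural for diffeomorphisms and for permutations of components. The vector of a cylinder is the copairing, because this holds for both factors. By dualising incoming boundaries we therefore obtain a TQFT, once we know that gluing two boundary components $Y$ and~$\overline Y$ corresponds to contraction. There are two cases.

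Suppose that $Y$ and~$\overline Y$ lie on different connected manifolds $W$ and~$W'$. Evaluate $v_W$ and~$v_{W'}$ on fillings of all the other boundary components. This gives the classes in $V(Y)$ and $V(\overline Y)$ of the resulting connected fillings, and their pairing is the value of~$g$ on their union. So $v_W\otimes v_{W'}$ contracts to $v_{W\cup_YW'}$. Also $a_k\otimes a_{k'}$ contracts to $a_{k+k'-2}$, as required.

Suppose that $Y$ and~$\overline Y$ lie on the same connected manifold~$W$, and let $W'$ be the result of gluing them. The contraction of~$a_k$ is the value of a connected surface of genus one, which is zero. On the other hand, $Y$ does not separate any closed manifold obtained by filling in~$W'$. So $v_{W'}=0$ by~(1), and both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realise}]
The condition is necessary by Theorem~\ref{thm:GR}. Conversely, let $\varphi$ be constant on the cosets of~$\Theta_d^0$. Let $\Zc_0$ be the complex TQFT constructed in the proof of Theorem~\ref{thm:unitary}(2). Since it separates these cosets, there is a map of sets $\beta\colon\Cb\lra\K$ with $\beta(\Zc_0(\Sigma))=\varphi(\Sigma)$ for all $\Sigma\in\Theta_d$.

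Let $T$ be the finite set consisting of~2 and the primes that divide the order of a homotopy group of one of the spaces $\Phi_r'$ used in the construction of~$\Zc_0$. Call a connected closed $d$-manifold a \textsl{$T$-sphere} if it is a $\Z/p$-homology sphere for all $p\in T$. Set $\iota(M):=1$ if $M$ is a $T$-sphere and $\iota(M):=0$ otherwise, and define
\[
g(M):=\iota(M)\,\beta(\Zc_0(M))\in\K .
\]
Then $g$ restricts to~$\varphi$ on homotopy spheres. It remains to check the hypotheses of Proposition~\ref{prop:handle}. The first one holds because a non-separating hypersurface gives a non-zero class in $H^1(M;\Z/2)$. For the second we fix a connected~$Y$ and show that the matrix $g(M\cup_YN)$ has only finitely many distinct rows.

We begin with the matrix $\iota(M\cup_YN)$. By the Mayer--Vietoris sequence, $M\cup_YN$ is a $\Z/p$-homology sphere if and only if
\[
\widetilde H^i(M;\Z/p)\oplus\widetilde H^i(N;\Z/p)\lra\widetilde H^i(Y;\Z/p)
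\]
is injective for $i\leqslant d-1$ and surjective for $i\leqslant d-2$. If one of the restriction maps from $M$ to~$Y$ in this range is not injective, then the row of~$M$ is zero. Otherwise the row is determined by the images of these maps, for which there are finitely many possibilities. So this matrix has finitely many distinct rows.

Next, $\Zc_0$ takes finitely many values on $T$-spheres. Indeed, for a $T$-sphere the right-hand side of~\eqref{eq:bound} is the same as for~$S^d$, and it equals one for $j>d+1$. So the sum~\eqref{eq:sum} has a bounded number of terms, and its weights lie in a finite set. By Proposition~\ref{prop:invariants}(2), the values of~$f$ lie in a finite set as well.

The complex matrix $(\iota\cdot\Zc_0)(M\cup_YN)$ thus has finitely many distinct entries. It has finite rank, being the entrywise product of two matrices of finite rank. A row is determined by its entries in a finite set of columns that spans the column space. So this matrix has finitely many distinct rows too. Finally, $g$ is a function of the pair $(\iota,\iota\cdot\Zc_0)$, so the same is true for the matrix of~$g$.
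\end{proof}

\subsection{Semisimplicity in positive characteristic}

For a TQFT $\Zc\colon\Bord_d\lra\Vect_\K$, the space $\Zc(S^{d-1})$ is a commutative algebra under the pair-of-pants product. For a semisimple TQFT this algebra is semisimple.

\begin{proposition}\label{prop:semisimple}
Let $\K$ have characteristic $p>0$, and assume that $\Zc(S^{d-1})$ is semisimple. If $\Sigma\in\Theta_d$ has $p$-power order, then $\Zc(M\#\Sigma)=\Zc(M)$ for all non-empty bordisms~$M$.
\end{proposition}

\begin{proof}
The vectors~$v_\Sigma$ of punctured homotopy spheres satisfy $v_\Sigma v_{\Sigma'}=v_{\Sigma\#\Sigma'}$ and $v_{S^d}=1$. If $\Sigma$ has order~$p^a$, then $(v_\Sigma-1)^{p^a}=v_\Sigma^{p^a}-1=0$. A commutative semisimple algebra has no non-zero nilpotent elements, so $v_\Sigma=1$.
\end{proof}

For example, by Theorem~\ref{thm:realise} every exotic Kervaire sphere is detected by a TQFT over the field with two elements, and every such TQFT is non-semisimple.

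\subsection{Connection to earlier work}\label{sec:connection}

Sums of the form~\eqref{eq:sum} go back to Quinn \cite{Qu}, and they are developed for general tangential structures in~\cite{RSP}. In Section~\ref{sec:coker} the summand is a bordism invariant, so the result is the partition function of a finite path integral theory in the sense of~\cite{RSP}. The detection theorem \cite[Thm.\,B]{RSP} is based on the tangential type of the manifold itself. It does not apply to homotopy spheres of even dimension greater than six, because $\pi_3\mathrm{SO}$ is infinite. What is new in Section~\ref{sec:coker} is the use of $\GO$, together with Lemma~\ref{lem:spheres}(2).

The invariant~\eqref{eq:f} is not a bordism invariant. In physical language, \eqref{eq:bulk} exhibits it as a boundary theory of a $\Z/2$ gauge theory in dimension $d+1$ whose action is the Browder--Brown form. Gauge theories with such an action appear in~\cite{HJJ}. The idea that the Arf--Kervaire invariant is an invertible theory with a topological boundary condition has been put forward in lectures by Johnson-Freyd and Reutter. Our proofs do not depend on these works. Lemma~\ref{lem:chooser} removes the dependence on the bounding manifold while keeping the set of structures finite, and this is what leads to an oriented theory in dimension~$d$.

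Finally, the obstruction of \cite{GR} also holds for extended TQFTs. We have constructed non-extended theories only, and we do not address whether the ones that detect~$\SK$ extend to lower dimensions.

\end{document}
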